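\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Breakdown of mass transport]{How solutions to mass transport equations on surfaces break down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On closed surfaces, we describe how a smooth optimal transport map becomes
discontinuous as the data are deformed. No curvature condition is placed on the
cost. Along a generic path of data avoiding the cut locus, the map is alternately
a diffeomorphism and discontinuous, and all transitions look alike. At a critical
time the map is exactly $C^{1/3}$ and has one singular point. A time $\tau$ later it
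is torn along an arc of size $\sqrt{\tau}$, and its rescaled graph converges to an
explicit surface with an elliptical hole. The optimal cost undergoes a fourth order
phase transition. We start from a McLean theorem which remains valid where the graph
stops being spacelike.
\end{abstract}
\maketitle

\section{Introduction}

By \cite{KMW}, the graph of an optimal transport map is a calibrated spacelike
Lagrangian submanifold of $M\times\bar M$. Warren \cite{W} drew from this an analogue
of McLean's theorem \cite{McL} for the Lie solutions of Delano\"e \cite{D}, which are
the volume preserving cost exponentials of closed $1$-forms.

\begin{theorem}[Warren]
Near a smooth Lie solution which is a diffeomorphism and avoids the cut locus, the
Lie solutions form a manifold of dimension $b_1(M)$.
\end{theorem}

The same implicit function argument deforms a smooth optimal map along with the cost
and the densities, but it does not say how far. Under the curvature condition (A3w)
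of Ma, Trudinger and Wang, with suitable convexity assumptions, the map stays smooth
\cite{MTW,TW}; on closed Riemannian manifolds, continuity under (A3w) alone was
recently obtained in \cite{O}. When (A3w) fails, as it does on any surface with a
point of negative curvature, Loeper \cite{Lo} found smooth densities whose optimal map
is discontinuous. De Philippis and Figalli \cite{DF} proved that the map is always
smooth outside a closed null set (see also \cite{OPR}). Much more is known about
singularities caused by a nonconvex target \cite{CJ,KiM,CL,MR}. For singularities
caused by the cost, to our knowledge, neither the way they form nor their shape has
been described. In this paper we describe both, in dimension two.

The setting is as follows. Let $M,\bar M$ be closed connected oriented surfaces, and
let $N\subset M\times\bar M$ be an open set, whose complement we call the cut locus.
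A \emph{datum} $\D=(c,\rho,\bar\rho)$ consists of a continuous cost which is smooth and
twisted on $N$, and smooth positive area forms of mass one. Optimal plans live on the
contact set $S(\D)$ of the Kantorovich potentials. We write $\UU$ for the open set of
data with $S(\D)\subset N$. Each of these has a unique optimal map $T$.

Put $b=-c$, and let $\omega=b_{i\bar s}\,dx^i\wedge dy^{\bar s}$ be the symplectic form of
\cite{KM}. A \emph{generalized Lie solution} is a closed oriented surface
$\Gamma\subset N$ on which $\omega$ and $\rho-\bar\rho$ vanish. Its \emph{class} is the
cohomology class of $b_i\,dx^i|_\Gamma$. We write
\[
\rho|_\Gamma=\bar\rho|_\Gamma=m\,dA
\]
for some area form $dA$ on $\Gamma$. The surface need not be a graph, and $m$ may change sign.

\begin{theorem}\label{mclean}
Suppose that $\D\in\UU$ has a continuous optimal map, or is a limit of such data. Then
$\Gamma=S(\D)$ is a smooth generalized Lie solution. For $\D'$ near $\D$ and small
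$a\in H^1(\Gamma,\R)$ there is a unique generalized Lie solution $\Gamma(\D',a)$ of
class $a$ near $\Gamma$, and it depends smoothly on parameters. The optimal map of $\D'$
is a smooth diffeomorphism if and only if $m>0$ on $\Gamma(\D',0)$. It is discontinuous
if $m<0$ somewhere on $\Gamma(\D',0)$.
\end{theorem}

Thus the moduli space continues past the point where the map becomes singular. Beyond
that point the surface folds over, like the multivalued solution of Burgers' equation,
and no longer represents the optimal plan. Our main result says what replaces it.

\begin{theorem}[Main Theorem]\label{main}
For an open and dense set of smooth paths $\D_\tau$, $0\le\tau\le1$, in $\UU$, finitely
many critical times divide $[0,1]$ into intervals on which $T_\tau$ is alternately a
smooth diffeomorphism and discontinuous. Move a critical time to $\tau=0$, with the
discontinuous side at $\tau>0$. Then:
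\begin{enumerate}
\item[(i)] As $\tau\uparrow0$, $\max|DT_\tau|$ is comparable to $|\tau|^{-1}$. The map $T_0$
is a homeomorphism, smooth except at one point $x_0$, and its H\"older exponent is
exactly $1/3$.
\item[(ii)] There are coordinates near $x_0$ and $T_0(x_0)$, smooth in $\tau$, such that
in the variables
\[
(\tau^{-3/2}x_1,\ \tau^{-1/2}x_2,\ \tau^{-1/2}y_1,\ \tau^{-3/2}y_2)
\]
the sets $S(\D_\tau)$ converge locally in the Hausdorff sense, as $\tau\downarrow0$, to
\[
S_*=\{(X_*(s,t),\,s,\,t,\,Y_*(s,t)):(s,t)\in\R^2\setminus E\}.
\]
Here $E$ is an open ellipse, and $X_*,Y_*$ are given explicitly in section \ref{model}.
\item[(iii)] In these variables, the entire set on which $T_\tau$ fails to be smooth converges
in Hausdorff distance to $\Sigma_*=\{(X_*(s,t),s):(s,t)\in\bar E\}$, an arc of a cubic curve.
Every subarc not containing an endpoint is a uniform limit of arcs of discontinuity
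of $T_\tau$. Across these $y_1$ jumps, up to $o(1)$, from one end of the chord
$\{t:(s,t)\in E\}$ to the other.
\item[(iv)] The optimal cost equals $W(\tau)+\kappa\,\tau_+^4+o(\tau^4)$, where $W$ is smooth and
$\kappa>0$ is explicit.
\end{enumerate}
\end{theorem}

Remark: Density holds even if only $\bar\rho_\tau$ may be perturbed. Critical times occur
for an open set of paths on every surface with a point of negative curvature, and
on surfaces without conjugate points the restriction to $\UU$ can be dropped
(Theorem \ref{riem}). The description of the tear is asymptotic. We do not prove that
the arcs in (iii) are smooth, we do not exclude much smaller tears next to them, and
we do not treat higher dimensions.

The regularity behind Theorem \ref{mclean} is in the tradition of Lewy and Heinz, whose
examples already show the exponent $1/3$ (see \cite{S}), and of the pseudoholomorphic
approach to Monge--Amp\`ere equations in \cite{G,La}. The heart of the paper is the
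analysis after the critical time. Partial Legendre transforms turn the limiting
transport problem into an obstacle problem for the nonlocal operator
$\partial_s^2\partial_t^2\Delta^{-1}$, which we solve exactly. The appearance of an ellipse,
and our use of plane waves to find it, are in the spirit of work on anisotropic
interaction energies \cite{MM,CS}.

Section 2 contains the regularity lemmas. In section 3 we prove Theorem \ref{mclean}
and identify the generic degeneration. The model problem is solved in section 4, and
convergence to it is proved in section 5. Section 6 applies the results to Riemannian
surfaces.

\section{Preliminaries}

\subsection{Contact sets}\label{contact}
On $N$ we require, in oriented charts,
\begin{gather}
y\mapsto D_xb(x,y)\ \text{ and }\ x\mapsto D_yb(x,y)\ \text{ are injective},\tag{A1}\\
\det b_{i\bar s}>0.\tag{A2}
\end{gather}
Data converge when the densities converge smoothly and the costs converge uniformly
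on $M\times\bar M$ and smoothly on compact subsets of $N$.

We recall some standard facts (cf.\ \cite[Chapters 5 and 10]{V}). There are continuous
potentials $u=\max_y(b-v)$ and $v=\max_x(b-u)$ such that a plan is optimal exactly when it
is concentrated on the zero set $S$ of
\[
\Psi(x,y)=u(x)+v(y)-b(x,y)\ge0 .
\]
The set $S$ is cyclically monotone and projects onto both factors. If $(x,y)\in S$, we call
$x$ and $y$ \emph{partners}. Suppose $S\subset N$. Then $u$ and $v$ are semiconvex, and
$D_xb(x,y)\in\partial u(x)$ on $S$. By (A1), almost every $x$ and almost every $y$ has exactly
one partner. Hence the optimal plan is unique and given by a map $T$, and the potentials
are unique up to a constant. The map $T$ is continuous at $x$ if and only if $x$ has one
partner, which happens if and only if $u$ is differentiable at $x$. If
$\D_j\to\D\in\UU$, the normalized potentials converge uniformly, so $S(\D_j)$ eventually lies
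in any given neighborhood of $S(\D)$.

Call $\D\in\UU$ \emph{intact} if every element of every $\partial u(x)$ has the form
$D_xb(x,y)$ with $(x,y)\in S$. This holds if $T$ is continuous. For intact data $S$ is
homeomorphic to the graph of $\partial u$, which by Minty's parametrization is a closed
connected surface. When uniformly semiconvex functions converge uniformly, every subgradient
of the limit is a limit of subgradients. So if intact data $\D_j$ converge to $\D\in\UU$, then
$\D$ is intact and $S(\D_j)\to S(\D)$ in Hausdorff distance.

\subsection{Smoothness of the contact set}
Define $\lambda=(\rho\bar\rho/\det b_{i\bar s})^{1/2}$ on $N$, using the same letters for the forms
and their densities. We call oriented coordinates centered at $p\in N$ \emph{normalized}
if $b_{i\bar s}=\delta_{is}$ and $\rho=\bar\rho=\lambda$ at $p$. In such coordinates, at $p$,
\begin{equation}\label{Omega}
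\Omega:=\omega+i\lambda^{-1}(\rho-\bar\rho)=d(x_1+iy_2)\wedge d(y_1+ix_2).
\end{equation}
So $\Omega$ is a $(2,0)$-form for an almost complex structure on $N$, and generalized Lie
solutions are pseudoholomorphic curves.

\begin{lemma}\label{smooth}
Let $\D\in\UU$, and suppose $S$ is a topological surface in a neighborhood $V$ of $p\in S$.
Then near $p$ it is a smooth surface on which $\omega$ and $\rho-\bar\rho$ vanish, with
estimates depending only on $V$ and on the data in $V$.

If $\D$ is intact, $S$ is a generalized Lie solution of class zero, with $m\ge0$, and both
projections have degree one. If intact data converge in $\UU$, their contact sets converge smoothly.
\end{lemma}

\begin{proof}
In normalized coordinates write $x=\xi+w$, $y=\xi-w$. As in \cite{MPW}, monotonicity gives
\[
(x-x')\cdot(y-y')\ge-o(1)\,|x-x'||y-y'|
\]
for points of $S$ near $p$. Hence in a small box $|\xi|<r$, $|w|<3r$, the set $S$ is the graph
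of a $2$-Lipschitz function $w(\xi)$. The domain of $w$ is closed in $B_r$, and it is open by
invariance of domain. So it is all of $B_r$.

For two points of $S$ we have
\[
b(x',y)-b(x,y)\le u(x')-u(x)\le b(x',y')-b(x,y').
\]
Thus $b_i\,dx^i=du$ along $S$, and $\omega$ vanishes almost everywhere on $S$. Since almost
every point has one partner, the area formula shows that $|\rho|$ and $|\bar\rho|$ restrict to
the same measure on $S$, namely the optimal plan. Where this measure has positive density,
the tangent plane is the graph of a linear map $P$ with $b_{i\bar s}P^{\bar s}_j$ positive
definite, so $\det P>0$. Therefore $\rho=\bar\rho$ almost everywhere on $S$.

With coefficients frozen at $p$, these two equations read $\operatorname{curl}w=0$ and
$\operatorname{div}w=0$. So
\[
\operatorname{curl}w+i\operatorname{div}w=F(\xi,w,Dw),
\]
where $F$ is smooth, and $\partial F/\partial(Dw)$ is as small as we please for $|Dw|\le2$ if $r$ is
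small. The Calder\'on--Zygmund inequality, applied to difference quotients, bounds $w$ in
$W^{2,4}_{\rm loc}\subset C^{1,1/2}_{\rm loc}$. Schauder estimates bound all higher derivatives.

In coordinates normalized at a given point of $S$, monotonicity gives $|Dw|\le1$ at that point.
The planes satisfying this inequality form a convex family. They carry a continuous
orientation, given by $\xi$, in which $\rho=\lambda\det(I+Dw)\,d\xi\ge0$. For intact data this
orients $S$, and then $\int_S\rho=\int_S\bar\rho=1$. The last statement follows from Hausdorff
convergence and the uniform estimates.
\end{proof}

\subsection{Stability of regular points}
We use the following result \cite[Theorem 4.3]{DF}. There is $\delta>0$ with this property. Let
$C_1,C_2$ be closed sets lying between $B_{1/3}$ and $B_3$. Let $u$ be $c$-convex, with
$\partial_cu(C_1)\subset B_3$, and suppose its map pushes $f1_{C_1}$ forward to $g1_{C_2}$. If
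\[
|f-1|,\ |g-1|,\ \|c+x\cdot y\|_{C^3(B_3\times B_3)},\ \|u-|x|^2/2\|_{C^0(B_3)}\le\delta,
\]
then $u\in C^1(B_{1/7})$.

\begin{lemma}\label{eps}
Let $\D_j\in\UU$. Suppose that in coordinates depending on $j$, after multiplication by
constants, the costs and densities converge smoothly on $U\times\bar U$ to data satisfying
(A2) with positive densities. Let $T:U\to\bar U$ be a diffeomorphism. Suppose that whenever
$(x_j,y_j)\in S(\D_j)$ and either $x_j$ converges in $U$ or $y_j$ converges in $\bar U$, the pair
converges to a point of the graph of $T$. Then every point of $U$ has a neighborhood on which
$T_j$ is smooth for all large $j$.
\end{lemma}

\begin{proof}
The normalized potentials converge locally uniformly to a smooth $u$ with $du=D_xb(x,T(x))$.
The matrix $u_{ij}-b_{ij}=b_{i\bar s}T^{\bar s}_j$ is nonnegative and invertible, and $T$ preserves
mass. As in \cite[section 3]{DF}, subtract functions of $x$ and of $y$ from the cost, make
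linear changes of variables, and dilate by a large fixed factor about the given point. For
large $j$ the result above then applies, with $C_1=\bar B_1$ and $C_2$ its set of partners. So
$T_j$ is continuous on a fixed neighborhood. By Lemma \ref{smooth} its graph converges smoothly
to the graph of $T$, and so is the graph of a smooth map.
\end{proof}

\section{Deformations}

\textbf{Proof of Theorem \ref{mclean}.} We prove it for every intact $\D$. The map
$(x,y)\mapsto(x,D_xb)$ identifies $N$ with an open subset of $T^*M$, and $\omega$ with the canonical
form, up to sign. In this picture $\Gamma$ stays Lagrangian as the data vary, and only the closed
form $\sigma=\rho-\bar\rho$ changes. In a Weinstein neighborhood, the nearby Lagrangian surfaces are
the graphs $\Gamma_\eta$ of small closed $1$-forms $\eta$ on $\Gamma$, and the class of $\Gamma_\eta$ is
$[\eta]$. Put
\[
\Phi(\eta,\D')=\sigma'|_{\Gamma_\eta}.
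\]
This $2$-form has integral zero, because both projections have degree one.

The variation field $V$ belonging to $\eta$ satisfies $\iota_V\omega|_\Gamma=\pm\eta$. By
(\ref{Omega}), $\Gamma$ is a Riemann surface and $\iota_V\Omega|_\Gamma$ has type $(1,0)$. So
$\iota_V\sigma|_\Gamma=\pm\lambda\ast\eta$, and Cartan's formula gives
\[
D\Phi(\eta)=\pm\,d(\lambda\ast\eta).
\]
This does not degenerate where $m=0$. The operator
\[
Lf=d(\lambda\ast df)
\]
is an isomorphism from $C^{k+2,\alpha}/\R$ onto the $C^{k,\alpha}$ forms of integral zero. The
implicit function theorem and elliptic regularity give the surfaces $\Gamma(\D',a)$.

If $\D'$ is intact and near $\D$, then $S(\D')$ is smoothly close to $\Gamma$ by Lemma
\ref{smooth}, and uniqueness gives
\begin{equation}\label{same}
S(\D')=\Gamma(\D',0).
\end{equation}
Hence $m\ge0$ on $\Gamma(\D',0)$ if $T'$ is continuous, and $m>0$ if $T'$ is smooth.

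Conversely, suppose $m>0$ on $\Gamma'=\Gamma(\D',0)$. Both projections are coverings of degree one,
so $\Gamma'$ is the graph of a diffeomorphism. Define $u',v'$ by $du'=b'_i\,dx^i$ and $u'+v'=b'$ on
$\Gamma'$. With a suitable constant they are uniformly close to $u,v$. So a negative minimum of
$\Psi'=u'+v'-b'$ would be attained in $N$. There $D_x\Psi'=0$, so by (A1) the point would lie on
$\Gamma'$, where $\Psi'=0$. Thus $\Psi'\ge0$, and the diffeomorphism is optimal. \qed

\subsection{Null points}
Let $\D$ be intact. A \emph{null point} is a zero of $m$ on $\Gamma=S(\D)$. Since $m\ge0$ and the
degree is one, every regular value of either projection has exactly one preimage. It
follows that if there is at most one null point, both projections are homeomorphisms.

Since $\rho=\bar\rho$ on $\Gamma$, neither projection has rank zero. So the tangent plane at a null
point $p$ is spanned by a vector tangent to $M$ and a vector tangent to $\bar M$. These pair to
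zero under $b_{i\bar s}$, as $\Gamma$ is Lagrangian. In suitable normalized coordinates they are
$\partial_{x_2}$ and $\partial_{y_1}$. From now on we write
\[
s=x_2,\qquad t=y_1,\qquad z=(s,t).
\]
Near $p$, the surface $\Gamma$ and its deformations are graphs $x_1=X(s,t)$, $y_2=Y(s,t)$. With
$dA=\lambda(p)\,dt\wedge ds$ we have
\begin{equation}\label{mass}
\rho X_t=\bar\rho\,Y_s=\lambda(p)\,m .
\end{equation}

\begin{lemma}\label{runge}
Let $p_1,\dots,p_l$ be distinct null points. By varying $\bar\rho$ alone, one can prescribe
arbitrarily the first variations of $m$ and $dm$ at $p_1,\dots,p_l$.
\end{lemma}

\begin{proof}
Let $U\subset\Gamma$ be the preimage of a small closed disc of regular values in $\bar M$. Varying
$\bar\rho$ in this disc by a form $\nu$ of integral zero moves $\Gamma$, to first order, by $df$ with
$Lf=\pm\nu$. So every function in the space $\mathcal H=\{f:\operatorname{spt}Lf\subset U\}$ arises in
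this way.

We claim that if $Lf$ vanishes to second order at each $p_i$, then the $3$-jets of $f$ at these
points are attained in $\mathcal H$. Let $\Lambda$ be a linear functional of the $3$-jets which
vanishes on $\mathcal H$. Since $\Lambda(1)=0$, there is a distribution $K$ with
$\Lambda(f)=\langle K,Lf\rangle$ for all $f$. It is constant in the interior of $U$, and we may take the
constant to be zero. By unique continuation $K$ is supported at the points $p_i$. As $L$ is elliptic
of order two and $\Lambda$ has order at most three, $K$ has order at most one. The claim follows.

By (\ref{Omega}), the principal part of $L$ at $p_i$ is a multiple of $\partial_s^2+\partial_t^2$. So at
one of the points we may take $f$ to be $s^2-t^2$ plus a cubic correction, or the real or imaginary
part of $(t+is)^3$, with zero $3$-jets at the other points. If the leading term of $f$ has degree
$d$, then $\delta X=\pm f_t+O(|z|^d)$, and (\ref{mass}) gives $\delta m=\pm f_{tt}+O(|z|^{d-1})$. The
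three resulting $1$-jets of $\delta m$ are independent.
\end{proof}

\subsection{Generic paths}
We say that a path has a \emph{simple crossing} at $\tau_0$ if $\D_{\tau_0}$ is intact, there is
exactly one null point, and at that point $D^2m>0$ and $\partial_\tau m\neq0$. Here $m$ is computed on
$\Gamma_\tau=\Gamma(\D_\tau,0)$.

\begin{proposition}\label{generic}
For an open and dense set of smooth paths in $\UU$, there are only finitely many times at which
$\D_\tau$ is intact and has a null point. They lie in $(0,1)$, and each is a simple crossing.
\end{proposition}

\begin{proof}
Let $Z$ be the set of pairs $(\tau,p)$ with $\D_\tau$ intact and $p$ a null point. It is compact by
Lemma \ref{smooth}. At its points $dm=0$ and $D^2m\ge0$. By section \ref{contact} and (\ref{same}),
the corresponding set for a nearby path lies close to $Z$. It consists of zeros of the maps
\[
J:(\tau,s,t)\mapsto(m,m_s,m_t),
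\]
defined in finitely many charts. The Jacobian of $J$ at a zero is $\partial_\tau m\cdot\det D^2m$. So we
are asking that this Jacobian be nonzero on $Z$, and that $\tau$ map $Z$ injectively into $(0,1)$. By
the inverse function theorem this is an open condition.

For density, replace $\bar\rho_\tau$ by $\bar\rho_\tau+\sum\beta_i\nu_i$. By Lemma \ref{runge} and
compactness, finitely many forms $\nu_i$ suffice to make $J$ a submersion in $(\beta,\tau,s,t)$ near
$\{0\}\times Z$. By Sard's theorem, $0$ is a regular value of $J$ for almost every small $\beta$. For
such $\beta$ the set $Z$ is finite. Under a further perturbation its points $(\tau_i,p_i)$ continue
smoothly as zeros of $J$, with $\delta\tau_i=-\delta m(p_i)/\partial_\tau m(p_i)$. By Lemma \ref{runge} we
can make the $\tau_i$ distinct from each other and from $0$ and $1$.
\end{proof}

At a simple crossing $\min m$ changes sign, and data which are not intact have discontinuous
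optimal maps. So Theorem \ref{mclean} and Proposition \ref{generic} give the first assertion of the
Main Theorem. It remains to prove (i)--(iv) at a simple crossing.

\section{The model problem}\label{model}

Fix a positive definite quadratic form $q(z)$ and a number $\theta\in\{0,1\}$. Put $k=\Delta q$. We
consider Lebesgue measure on two copies of $\R^2$, with
\[
b_*(x,y)=x_1y_1+x_2y_2-\tfrac k4\,x_2^2y_1^2 .
\]
Since $k>0$, this cost violates (A3w). There are unique odd cubic polynomials $X^\circ,Y^\circ$ with
\begin{equation}\label{formal}
X^\circ_t=Y^\circ_s=m^\circ:=q-\theta,\qquad X^\circ_s+Y^\circ_t=kst,\qquad X^\circ_s(0)=0 .
\end{equation}
These equations say that $\omega$ and $\rho-\bar\rho$ vanish on the surface
$\Gamma^\circ=\{(X^\circ,s,t,Y^\circ)\}$. For $\theta=1$ this surface folds over on $\{q<1\}$. By
(\ref{formal}) there are polynomials $P^\circ,Q^\circ$, vanishing at $0$, with
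\[
P^\circ_t=-X^\circ,\qquad Q^\circ_s=Y^\circ,\qquad P^\circ-Q^\circ+\tfrac k4s^2t^2=0 .
\]
The potentials on $\Gamma^\circ$ are $x_1t+P^\circ$ and $sy_2-Q^\circ$.

\subsection{The ellipse}

\begin{lemma}\label{ellipse}
There are $\gamma>0$ and a positive definite symmetric matrix $A$ with the following property. Let
\[
E=\{|Az|<1\},\qquad \psi=\gamma\,(1-|Az|^2)_+^2,\qquad G=\tfrac1{2\pi}\log|z|\ast\psi .
\]
Then $G$ is locally $C^{3,1}$ and is a polynomial in $E$. The function $m_*=q-1-G_{sstt}$ vanishes
in $E$ and is positive outside $\bar E$. Moreover
\begin{equation}\label{energy}
\mathcal E:=\tfrac12\int_{\R^2}|\nabla G_{st}|^2=\tfrac1{12}\gamma|E| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the average over unit vectors $e$, and put
\[
F(r)=1-4r^2+\tfrac83r^4-\tfrac83|r|(r^2-1)_+^{3/2}.
\]
Then $\langle F(w\cdot e)\rangle=(1-|w|^2)_+^2$. Indeed, the polynomial part has average
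$(1-|w|^2)^2$. For $\varrho=|w|>1$, the substitution $r^2-1=(\varrho^2-1)\zeta$ gives
\[
\frac2\pi\int_1^\varrho\frac{\frac83r(r^2-1)^{3/2}}{\sqrt{\varrho^2-r^2}}\,dr
=\frac{8}{3\pi}B\big(\tfrac52,\tfrac12\big)(\varrho^2-1)^2=(\varrho^2-1)^2 .
\]
Also $F(r)=O(r^{-2})$ at infinity, and $-F''=8-32r^2+g$, where $g=0$ for $|r|<1$ and
\[
g(r)=\frac{8|r|(4r^2-3)}{\sqrt{r^2-1}}>0\qquad\text{for }|r|>1 .
\]
Taking the Laplacian of the averaging identity shows that $\langle g(w\cdot e)\rangle=16|w|^2-8$ for
$|w|>1$. In particular this average is locally bounded.

Write $\xi=Ae$, and choose $F_2$ with $F_2''=F$. The function
$\gamma\langle|\xi|^{-2}F_2(z\cdot\xi)\rangle$ has Laplacian $\psi$, and its Hessian tends to zero at
infinity. By Liouville's theorem it differs from $G$ by an affine function. Hence $G$ is a polynomial
in $E$ and has locally bounded fourth derivatives. With $h(\xi)=\xi_1^2\xi_2^2/|\xi|^2$,
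\[
-G_{sstt}=\gamma\big\langle h(\xi)\big(8-32(z\cdot\xi)^2+g(z\cdot\xi)\big)\big\rangle .
\]
Suppose that
\begin{equation}\label{match}
8\gamma\langle h(Ae)\rangle=1,\qquad 32\gamma\langle h(Ae)(z\cdot Ae)^2\rangle=q(z).
\end{equation}
Then $m_*=\gamma\langle h(\xi)g(z\cdot\xi)\rangle$, which has the required signs.

To solve (\ref{match}), regard $q$ as a matrix, and minimize the strictly convex function
\[
H\mapsto\tfrac12\big\langle h(e)\,(e^THe)^{-2}\big\rangle+\operatorname{tr}(qH)
\]
over positive definite $H$. It tends to infinity as $H\to\infty$. By Fatou's lemma it also does so as
$H$ becomes singular, since $h$ vanishes on the circle to order at most two, while the other factor
acquires a pole of order four. At the minimum,
$\langle h(e)(z\cdot e)^2(e^THe)^{-3}\rangle=q(z)$. With $A=H^{-1/2}$, the change of variables
$e\mapsto Ae/|Ae|$ turns this into
\[
\det A\,\langle h(Ae)(z\cdot Ae)^2\rangle=q(z).
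\]
The two left sides in (\ref{match}) have degrees $2$ and $4$ in $A$. So we can scale $A$ and choose
$\gamma$ to satisfy both equations.

Finally, integration by parts gives $2\mathcal E=-\int\psi\,G_{sstt}=\int(1-q)\psi$. We have
$\int\psi=\gamma|E|/3$. By (\ref{match}), $\operatorname{tr}(qA^{-2})=4$, which gives
$\int q\psi=\gamma|E|/6$.
\end{proof}

For example, if $q$ is a multiple of $s^2+t^2$, then $E=\{q<2\}$, which has twice the area of the
folded region. When $\theta=0$ we set $\psi=G=0$, $m_*=q$ and $E=\emptyset$, and we read $\bar E$ as
$\{0\}$.

\subsection{The solution}
Let $P,Q$ be $C^1$ functions which are superlinearly concave in $t$ and superlinearly convex in $s$,
respectively, and satisfy $P-Q+\frac k4s^2t^2=\psi$. Define
\[
u(x)=\max_t\,[x_1t+P(x_2,t)],\qquad v(y)=\max_s\,[sy_2-Q(s,y_1)].
\]
At $(x,y)=(x_1,s,t,y_2)$ we then have
\begin{equation}\label{split}
u+v-b_*=\big[u-x_1t-P\big]+\big[v-sy_2+Q\big]+\psi .
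\end{equation}
All three terms are nonnegative. The first vanishes exactly when $x_1=-P_t$, and the second exactly
when $y_2=Q_s$. If one of $x,y$ stays bounded and the other tends to infinity, the sum tends to
infinity. We call this last property \emph{coercivity}.

Apply this to $P_*=P^\circ+G_{ss}$ and $Q_*=Q^\circ-G_{tt}$, for which
$-\partial_t^2P_*=\partial_s^2Q_*=m_*\ge0$. Call the resulting function (\ref{split}) $\Psi_*$. Its zero
set is
\[
S_*=\{(X_*,s,t,Y_*):z\notin E\},\qquad X_*=X^\circ-G_{sst},\quad Y_*=Y^\circ-G_{stt}.
\]
Since $\partial_tX_*=\partial_sY_*=m_*$, the set $S_*$ projects onto both factors. On $\bar E$, the
function $X_*$ is a cubic polynomial in $s$ alone. So $\Sigma_*=\{(X_*,s):z\in\bar E\}$ is an arc, and
the partners of a point on it come from the ends of the corresponding chord of $\bar E$. Over the
complement of $\Sigma_*$, the set $S_*$ is the graph of an area preserving diffeomorphism $T_*$ onto
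an open set, whose points also have only one partner. This graph is dense in $S_*$.

\begin{lemma}\label{maximal}
A $b_*$-cyclically monotone set containing $S_*$ equals $S_*$.
\end{lemma}

\begin{proof}
Let $(x,y)$ belong to the set. Join a point of $S_*$ over $x$ to a point of $S_*$ over $y$ by a
Lipschitz path in $S_*$. Subdivide it evenly by points $(x^i,y^i)$, $0\le i\le l$, with $x^0=x$ and
$y^l=y$. Cyclical monotonicity gives
\[
\Psi_*(x,y)\le\sum_{i<l}\Psi_*(x^i,y^{i+1}).
\]
Each term is at most $\Psi_*(x^i,y^{i+1})+\Psi_*(x^{i+1},y^i)$. This is a mixed second difference of
$b_*$, so it is $O(l^{-2})$. Hence $\Psi_*(x,y)=0$.
\end{proof}

\subsection{Truncation}
Let $\chi$ be a standard cutoff, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R$ large. Put
\[
P_R=P^\circ+\chi G_{ss},\qquad Q_R=Q^\circ+\chi G_{ss}-\psi,\qquad \phi=-\chi G_{st}.
\]
Derivatives of $G$ of order $l\ge2$ are $O(|z|^{-l})$, while $m^\circ\ge c|z|^2$ for large $z$. So $P_R$
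is concave in $t$, $Q_R$ is convex in $s$, and $m^\circ+\phi_{st}\ge0$. Let $u_R,v_R$ and
$\Psi_R=u_R+v_R-b_*$ be as in (\ref{split}). Outside a compact set, $u_R$ and $v_R$ are the potentials
of $\Gamma^\circ$.

Let $\Box=[-L_0,L_0]^2$ be a square containing $B_{2R}$. Let $\pi^\circ$ be the signed measure
$m^\circ\,ds\,dt$ on the part of $\Gamma^\circ$ over $\Box$. Let $\pi_R\ge0$ be the image of
$(m^\circ+\phi_{st})\,ds\,dt$ on $\Box$ under
\[
z\mapsto(X^\circ+\phi_s,\,s,\,t,\,Y^\circ+\phi_t).
\]

\begin{lemma}\label{trunc}
The measures $\pi_R$ and $\pi^\circ$ have the same marginals, and
\[
|\Psi_R-\Psi_*|\le CR^{-2},\qquad \int\Psi_R\,d\pi_R\le CR^{-4},\qquad
\lim_{R\to\infty}\int b_*\,d(\pi_R-\pi^\circ)=-\mathcal E .
\]
Here $\mathcal E=0$ if $\theta=0$.
\end{lemma}

\begin{proof}
Change variables in $t$ for each fixed $s$. Both first marginals are Lebesgue measure on
$\{|s|\le L_0,\ X^\circ(s,-L_0)\le x_1\le X^\circ(s,L_0)\}$. The second marginals are treated in the same way.

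The first estimate holds because $P_R-P_*$ and $Q_R-Q_*$ are $O(R^{-2})$. For the second, $\psi$
vanishes $\pi_R$-almost everywhere. The two brackets in (\ref{split}) vanish at the points of $\pi_R$
unless $R\le|z|\le2R$. In that annulus $x_1+\partial_tP_R$ and $y_2-\partial_sQ_R$ are $O(R^{-3})$, and
$-\partial_t^2P_R$ and $\partial_s^2Q_R$ are at least $cR^2$ nearby. So the brackets are $O(R^{-8})$, on a
set of mass $O(R^4)$.

For the limit, write $X=X^\circ+\phi_s$ and $Y=Y^\circ+\phi_t$. The integrand of $\int b_*\,d\pi_R$ is
$tXX_t+sYY_s-\frac k4s^2t^2X_t$. Integrating by parts,
\[
\int b_*\,d(\pi_R-\pi^\circ)=-\tfrac12\int|\nabla\phi|^2+\int(X^\circ_s+Y^\circ_t-kst)\,\phi .
\]
The last term vanishes by (\ref{formal}), and the first tends to $-\mathcal E$.
\end{proof}

\section{Crossing the critical time}

Let $\tau=0$ be a simple crossing, with null point $p_0=(x_0,y_0)$ and $\partial_\tau m<0$.

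\subsection{Normal form}
Choose points $p_\tau\in\Gamma_\tau$ depending smoothly on $\tau$. Center coordinates at $p_\tau$, using
$D_yb(\cdot,y_\tau)$ as the coordinate on $M$ and $D_xb(x_\tau,\cdot)$ as the coordinate on $\bar M$.
Normalize them by affine maps, so that $T_{p_0}\Gamma_0$ is spanned by $\partial_{x_2}$ and
$\partial_{y_1}$. Subtracting smooth functions of $x$ and of $y$ from $b$ does not affect the problem,
so we may assume
\[
b=x\cdot y+O(|x|^2|y|^2).
\]
Write $\Gamma_\tau$ near $p_\tau$ as a graph $(X,s,t,Y)$. The substitution
$(\alpha x_1,x_2/\alpha,y_1/\alpha,\alpha y_2)$ multiplies $m$ by $\alpha^2$, so we may assume
$\partial_\tau m(p_0)=-1$. The substitution $(x_1-\beta x_2,x_2,y_1,y_2+\beta y_1)$, with $\beta=\beta(\tau)$,
lets us assume $X_s(0)=0$ for all $\tau$. Then
\begin{equation}\label{mexp}
m=q(z)-\tau+O(|z|^3+|\tau||z|+\tau^2),\qquad q>0 .
\end{equation}
At $\tau=0$, equation (\ref{mass}) gives $X_t,Y_s=O(|z|^2)$, and the Lagrangian condition gives
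$X_s+Y_t=O(|z|^2)$. These force the quadratic terms of $X$ and $Y$ to vanish. Hence
\begin{equation}\label{Xexp}
X,\,Y=O(|z|^3+|\tau||z|).
\end{equation}

\textbf{Proof of (i).} For $\tau<0$, the minimum of $m$ is comparable to $|\tau|$. We have
$|DT_\tau|\le C/m$, and $\partial y_1/\partial x_1=1/X_t$ is comparable to $1/|\tau|$ at $p_\tau$. For $\tau=0$,
(\ref{mass}) and (\ref{mexp}) give $|X(s,t)-X(s,t')|\ge c|t-t'|^3$. So $T_0$ is $C^{1/3}$. The exponent
is sharp by (\ref{Xexp}) on the line $s=0$. \qed

\subsection{Blowing up}
Let $\tau_j\downarrow0$ and $r_j\downarrow0$. Assume that either $r_j^2=\tau_j$, in which case we put
$\theta=1$, or $\tau_j/r_j^2\to0$, in which case we put $\theta=0$. Pass to the variables
\[
(r_j^{-3}x_1,\ r_j^{-1}x_2,\ r_j^{-1}y_1,\ r_j^{-3}y_2).
\]
Divide the cost and the potentials by $r_j^4$, and all measures by $\lambda(p_{\tau_j})r_j^4$. We denote
the rescaled cost, surface, contact set and optimal plan by $b_j,\Gamma_j,S_j,\pi_j$. They are still
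defined globally on $M\times\bar M$, but the words ``bounded'' and ``compact'' now refer to the new
variables.

The densities converge to $1$, and $b_j\to b_*$, smoothly on compact sets; here $k$ is the value of
$-\partial_{x_2}^2\partial_{y_1}^2b$ at $p_0$. By (\ref{mexp}) and (\ref{Xexp}), the rescaled functions $X,Y$
converge smoothly to odd cubic polynomials. The equations of $\Gamma_j$ pass to the limit and become
(\ref{formal}). Thus $k=\Delta q$ and $\Gamma_j\to\Gamma^\circ$.

\begin{proposition}\label{blowup}
The sets $S_j$ converge locally in the Hausdorff sense to $S_*$, and
\[
\int b_j\,d\pi_j-\int_{\Gamma_j}b_j\,\rho\ \longrightarrow\ -\mathcal E .
\]
\end{proposition}

\begin{proof}
Passing to a subsequence, assume that $S_j$ converges to a closed set $S_\infty$.

\emph{Step 1: the folded surface.} By (\ref{mexp}), $m>0$ on $\Gamma_j$ outside a fixed compact set.
Moreover,
\begin{equation}\label{proper}
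\text{on $\Gamma_j$, a bound on $x$ or on $y$ implies a bound on $z$, uniformly in $j$.}
\end{equation}
Indeed, points of $\Gamma_j$ with $x$ bounded tend to $p_0$ in the original variables, because $T_0$ is a
homeomorphism. In those variables (\ref{mass}), (\ref{mexp}) and (\ref{Xexp}) give
\[
|X(s,t)|\ge c|t|^3-C\big(\tau|t|+\tau|s|+|s|^3\big),
\]
and the bound follows. The argument for $y$ is the same.

Since the degrees are one, there is a fixed compact set outside which each projection of $\Gamma_j$ has
a smooth inverse. Define $u_j^\circ,v_j^\circ$ on $\Gamma_j$ by $du_j^\circ=(b_j)_i\,dx^i$ and
$u_j^\circ+v_j^\circ=b_j$, with both vanishing at the origin. Outside this compact set they are smooth
functions on $M$ and $\bar M$. They converge locally uniformly to the potentials of $\Gamma^\circ$.

\emph{Step 2: test potentials.} Fix a large $R$. Take a cutoff $\zeta$ with compact support
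$K\subset\R^2$, equal to $1$ on a large ball. The ball should contain the compact set of Step 1, and the
sets where $u_R,v_R$ differ from the potentials of $\Gamma^\circ$. Put
\[
\Psi_j=\big[\zeta u_R+(1-\zeta)u_j^\circ\big](x)+\big[\zeta v_R+(1-\zeta)v_j^\circ\big](y)-b_j(x,y).
\]
Then $\Psi_j\to\Psi_R$ locally uniformly. Also $r_j^4\Psi_j$ converges uniformly on $M\times\bar M$ to the
function $\Psi$ of $\D_0$. So for large $j$ we have $\{\Psi_j<1\}\subset N$. By (A1), it follows that
\begin{equation}\label{crit}
\text{if $\Psi_j(x,y)<1$, $y\notin K$ and $D_y\Psi_j(x,y)=0$, then $(x,y)\in\Gamma_j$.}
\end{equation}
The same holds with $x$ and $y$ interchanged. We deduce two facts.

(a) \emph{For each compact $K_1$ there is a ball $K_2$ such that, for large $j$, $\Psi_j\ge1$ whenever one
of $x,y$ lies in $K_1$ and the other lies outside $K_2$.}

To see this, choose $K_2\supset K$ so large that $\Psi_R\ge2$ on $K_1\times\partial K_2$, and that all points
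of $\Gamma_j$ with $x\in K_1$ have $y$ in the interior of $K_2$. This is possible by coercivity and
(\ref{proper}). Fix $x\in K_1$, and minimize $\Psi_j(x,\cdot)$ over the closure of $\bar M\setminus K_2$. A
minimum less than $1$ cannot occur on $\partial K_2$. By (\ref{crit}) it cannot occur in the interior
either. The other case is symmetric.

(b) \emph{For large $j$, $\Psi_j\ge0$ outside a fixed compact set.}

To see this, apply (a) with $K_1=K$. Suppose that $y\notin K_2$ and $\min_x\Psi_j(x,y)<0$. By (a) the
minimizer $x$ lies outside $K$. By (\ref{crit}), $(x,y)\in\Gamma_j$. Since neither $x$ nor $y$ is in $K$,
this gives $\Psi_j(x,y)=0$, a contradiction. Again the other case is symmetric.

By (b), the convergence $\Psi_j\to\Psi_R\ge0$, and the bound on the densities,
\begin{equation}\label{neg}
\int\Psi_j^-\,d\pi_j\to0 .
\end{equation}

\emph{Step 3: a competitor.} By (\ref{proper}) we may choose the square $\Box$ so large that $m>0$ and
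$\Psi_j=0$ on the part of $\Gamma_j$ outside $\Box$. The signed measure $\rho|_{\Gamma_j}$ has the prescribed
marginals, because the degrees are one. Its part over $\Box$ converges weakly to $\pi^\circ$. The marginals
of this part are nonnegative, by the change of variables used in Lemma \ref{trunc}. They lie in a fixed
compact set and converge weakly to the marginals of $\pi_R$. By the gluing lemma \cite[Chapter 1]{V},
they have couplings which converge weakly to $\pi_R$.

Replace the part of $\rho|_{\Gamma_j}$ over $\Box$ by such a coupling. We obtain a nonnegative plan $\pi_j'$
with the same marginals as $\pi_j$, and
\begin{equation}\label{comp}
\int\Psi_j\,d\pi'_j\to\int\Psi_R\,d\pi_R,\qquad
\int b_j\,d\pi'_j-\int_{\Gamma_j}b_j\,\rho\to\int b_*\,d(\pi_R-\pi^\circ).
\end{equation}
Since $\pi_j$ is optimal,
\[
0\le\int b_j\,d\pi_j-\int b_j\,d\pi_j'=\int\Psi_j\,d\pi_j'-\int\Psi_j\,d\pi_j .
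\]
By (\ref{neg}), (\ref{comp}) and Lemma \ref{trunc},
\begin{equation}\label{gap}
\limsup_{j\to\infty}\Big[\int b_j\,d(\pi_j-\pi_j')+\int\Psi_j^+\,d\pi_j\Big]\le CR^{-4},
\end{equation}
where both terms in the bracket are nonnegative. Letting $R\to\infty$ in (\ref{comp}) and (\ref{gap})
proves the second assertion.

\emph{Step 4: the limit set.} Let $U\subset\R^2$ be a closed disc, and let $R$ be large. By (\ref{gap}) there
are points $(x_j,y_j)\in S_j$ with $x_j\in U$ and $\Psi_j(x_j,y_j)\le CR^{-4}/|U|<1$. By (a) the $y_j$ are
bounded. So $S_\infty$ contains a point over $U$ at which
\[
\Psi_*\le CR^{-4}/|U|+CR^{-2}.
\]
Let $R\to\infty$ and use coercivity. We find that $S_\infty$ meets $S_*$ over $U$. As $U$ is arbitrary,
$S_\infty$ contains the graph of $T_*$, and hence contains $S_*$. It is $b_*$-cyclically monotone, being a
limit of cyclically monotone sets. By Lemma \ref{maximal}, $S_\infty=S_*$.
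\end{proof}

\subsection{Proof of the Main Theorem}
Part (ii) is Proposition \ref{blowup} with $\theta=1$. For (iv), put
$W(\tau)=\int_{\Gamma_\tau}c_\tau\,\rho_\tau$. This is smooth, and it is the optimal cost for $\tau\le0$. Undoing
the scaling in Proposition \ref{blowup} and using (\ref{energy}), we obtain (iv) with
\[
\kappa=\tfrac1{12}\,\lambda(p_0)\,\gamma\,|E| .
\]

For (iii) we use both values of $\theta$. In the unscaled coordinates put $\|x\|=|x_1|^{1/3}+|x_2|$ and
$\|y\|=|y_1|+|y_2|^{1/3}$. First we show that, at any of the scales $r_j$ considered above, points of
$S_j$ with $x$ bounded have $y$ bounded, and conversely. Otherwise there are partners $x_j,y_j$ with,
say, $\|x_j\|\le Cr_j$ and $\|y_j\|/r_j\to\infty$. They tend to $p_0$. Apply Proposition \ref{blowup} at the
scale $\|y_j\|$, for which $\theta=0$. We get a point $(0,y)\in S_*$ with $\|y\|=1$. But for $\theta=0$ the only
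partner of $0$ is $0$, a contradiction.

It follows that Lemma \ref{eps} applies, in the rescaled variables, near every point outside $\Sigma_*$. It
also applies in the original variables near every point other than $x_0$. Now let $T_{\tau_j}$ fail to be
smooth at $x_j$. Then $x_j\to x_0$. Suppose that $\|x_j\|/\sqrt{\tau_j}\to\infty$ along a subsequence. At the
scale $r_j=\|x_j\|$ we have $\theta=0$ and $\Sigma_*=\{0\}$, and Lemma \ref{eps} gives a contradiction. So the
$x_j$ are bounded at the scale $\sqrt{\tau_j}$. By Lemma \ref{eps} again, all their limit points lie in
$\Sigma_*$.

It remains to find the arcs. Work at the scale $\sqrt\tau$. Write the chords of $E$ as
$t_-(s)<t<t_+(s)$ for $|s|<s_0$, and fix $s_1<s_0$. Take a rectangle $|s|\le s_1$, $|x_1|\le C$ whose sides
$x_1=\pm C$ lie on opposite sides of $\Sigma_*$. For small $\tau$, every partner of a point in the rectangle
satisfies either $t\ge t_+(s)-o(1)$ or $t\le t_-(s)+o(1)$. Let $A_+$ and $A_-$ be the sets of points having
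a partner of the first and of the second kind. These sets are closed and cover the rectangle. Each of
them contains one of the sides $x_1=\pm C$.

If $(x,y)$ and $(x',y')$ are contact pairs with $x_2=x_2'$ and $x_1'<x_1$, monotonicity gives
\[
0\le\int_{x_1'}^{x_1}\big[\partial_{x_1}b_j(\cdot,x_2,y)-\partial_{x_1}b_j(\cdot,x_2,y')\big]
=(x_1-x_1')\,\big(y_1-y_1'+o(1)\big).
\]
So on each line $x_2=s$, the set $A_-$ lies weakly to the left of $A_+$, and the two meet in exactly one
point. The closed set $A_+\cap A_-$ is therefore the graph of a continuous function of $s$. Its points
have two partners, so $T_\tau$ is discontinuous there. By (ii), this graph converges uniformly to the
corresponding part of $\Sigma_*$, and the two partners have $y_1\to t_\pm(s)$. Since $s_1<s_0$ is arbitrary,
(iii) follows. \qed

\medskip
Remark: This section also applies to curves in the moduli space of Lie solutions. Take closed
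$1$-forms $\alpha$ on $M$ and $\bar\alpha$ on $\bar M$ which are cohomologous on $\Gamma_0$, and write
$\alpha-\bar\alpha=dF$ near $\Gamma_0$. Cut $F$ off and shrink $N$. Then the Lie solutions of class
$\tau[\alpha]$ for $b$ are the solutions of class zero for $b-\tau F$. So (i)--(iv) describe how smooth Lie
solutions end at a simple crossing.

\section{Riemannian surfaces}

Let $M=\bar M$ be a closed oriented Riemannian surface, let $c=d^2/2$, and let $N$ be the complement of
the Riemannian cut locus. Only the densities vary.

\begin{theorem}\label{riem}
(a) If the curvature is negative somewhere, a nonempty open set of paths in $\UU$ satisfies the
conclusions of the Main Theorem and has at least one critical time.

(b) If $M$ has no conjugate points, the conclusions hold for an open and dense set among all smooth paths
of positive densities. Away from the critical times, ``discontinuous'' then refers to the velocity field
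$\nabla u$.
\end{theorem}

Both parts apply, for instance, to every hyperbolic surface.

\begin{proof}
(a) Let $B$ be a closed ball of small diameter $\delta$ about a point $x_0$ where the curvature $K_0$ is
negative. We first show that $\D\in\UU$ whenever $\rho-\bar\rho$ is supported in $B$. For partners $x,y$, the
inequality $u(y)+v(y)\ge0$ gives
\[
u(y)-u(x)\ge d^2(x,y)/2 .
\]
The function $f=(u-\max_Bu)_+$ has the same integral against $\rho$ and $\bar\rho$, and it does not decrease
under $T$. So $T$ is the identity, and $du=0$, almost everywhere on $\{f>0\}$. Hence $f=0$. In the same way
$u\ge\min_Bu$. Since $u$ has Lipschitz constant at most $\operatorname{diam}M$, we get
$d^2(x,y)\le2\delta\operatorname{diam}M$ on $S$. For small $\delta$ this keeps $S$ away from the cut locus.

These data form a convex set containing the data with $\rho=\bar\rho$, whose optimal map is the identity.
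Following \cite{Lo}, we show that not all of them are intact. In normal coordinates at $x_0$ take
$y_\pm=(\pm\epsilon,0)$, and put
\[
u_\infty(x)=\max_\pm\tfrac12\big(\epsilon^2-d^2(x,y_\pm)\big).
\]
Then $u_\infty(x_0)=0$ and $0\in\partial u_\infty(x_0)$. But for small $\epsilon$,
\[
u_\infty(0,\epsilon)=-\tfrac12\epsilon^2+\tfrac16K_0\epsilon^4+O(\epsilon^5)<-\tfrac12\epsilon^2 .
\]
So the subgradient $0$ does not come from a partner of $x_0$. The potential $u_\infty$ transports the
normalized area of $B$ to a measure on $\{y_\pm\}$. Approximate these two measures by smooth positive densities
which agree outside $B$. A subsequence of the potentials converges, and on $B$ the limit equals $u_\infty$ up
to a constant. If the approximating data were all intact, the limiting argument of section \ref{contact}
would make $x_0$ its own partner, contradicting the last display.

So there is a path in $\UU$ from a datum with a smooth optimal map to a datum which is not intact. Both
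endpoint conditions are open. Now apply the Main Theorem to the nearby paths.

(b) Replace $N$ by the tangent bundle, which is mapped to $M\times M$ by the local diffeomorphism
$(x,V)\mapsto(x,\exp_xV)$ and carries the smooth cost $|V|^2/2$. Replace $S$ by the compact set of minimizing
vectors $V$ with $\Psi(x,\exp_xV)=0$. For all densities, the potentials are uniformly semiconvex and depend
continuously on the data. We have $V\in\partial u(x)$ on $S$, and both projections of $S$ are injective over
almost every point. Each smooth local branch of the cost is at least $d^2/2$, so $S$ is locally a contact set
for that branch.

These are the only properties used in the definition of intact data, in Lemma \ref{smooth}, in the
construction of $\Gamma(\D',0)$ and (\ref{same}), in Lemma \ref{runge}, and in Proposition \ref{generic}. So along
a generic path, each intact datum has at most one null point. Then $S$ projects homeomorphically to $M$, so
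partners are joined by a unique minimizing geodesic. As there are no conjugate points, the datum lies in
$\UU$. Theorem \ref{mclean} and section 5 therefore apply near every intact time. At all other times $u$ is not
$C^1$.
\end{proof}

\end{document}
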